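\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\val}{\textnormal{val}}
\newcommand{\poly}{\textnormal{poly}}

\begin{document}
\title{Local decoding of Reed--Muller codes at every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g$ be an arbitrary function of $n$ variables over a prime field, and fix a degree $d$. The number of degree $d$ polynomials that are almost closest to $g$ can be exponential in $n^{d-1}$, so list decoding is impossible in general. We show that local decoding is always possible. Over every fixed prime field, including $\F_2$, we give an algorithm that selects a polynomial whose distance from $g$ is within $\eps$ of the minimum, and evaluates it at any requested point, using $\widetilde O(1/\eps^2)$ nonadaptive queries to $g$. This number is independent of $n$ and is optimal up to logarithmic factors. The running time is linear in $n$ and quasipolynomial in $1/\eps$. Over growing fields both bounds are polynomial in the field size, as long as $1/\eps$ is.

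As consequences we obtain a Goldreich--Levin algorithm of every degree with nearly optimal query complexity in both $n$ and $\eps$, local list decoding up to the minimum distance with $\widetilde O(1/\eps^2)$ queries, and a local algorithmic inverse theorem for the Gowers norms in large characteristic. The proof of the main theorem is elementary, and uses no regularity lemma and no inverse theorem.
\end{abstract}

\section{Introduction}

Let $\F$ be a prime field of size $p$, and let $\P_d(\F^n)$ be the space of polynomials $P:\F^n\to\F$ of total degree at most $d$, that is, the Reed--Muller code of order $d$. Suppose that we have query access to a word $g:\F^n\to\F$, and write $\dist(P,g)=\Pr_x[P(x)\ne g(x)]$. A ball around $g$ whose radius is bounded below the minimum distance of the code contains a number of codewords independent of $n$ \cite{GKZ,BL14,BL15}. A short advice string then singles out any one of them. At larger radii this fails. For example, let $p=2$ and let $g$ be zero on the hyperplane $x_1=0$ and random elsewhere. Every polynomial $x_1B(x)$ with $\deg B<d$ is at distance about $1/4$ from $g$, and no codeword is noticeably closer. To decode such a word locally, independent executions, each of which sees a few values of $g$, have to agree on one out of $\exp(\Omega(n^{d-1}))$ equally good answers. In the example one would take $B=0$. We show that a consistent choice can be made for every word.

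To state the result, let $0<\eps\le 1/2$ and put
\begin{equation}\label{eq:par}
s=\lceil\log_p(1/\eps)\rceil+1,\qquad Q=p^{2d}\,\eps^{-2}\,(s\log p)^{C},\qquad T=p^{s^C},
\end{equation}
where $C=C(d)$ is a large enough constant. A randomized oracle algorithm $M$ \emph{computes $P$ from $g$} if $\Pr[M^g(x)=P(x)]\ge 7/8$ for every $x\in\F^n$. We call an algorithm \emph{local} if it makes at most $Q$ nonadaptive queries and runs in time $nT$.

\begin{thm}\label{thm:main}
Let $d\in\N$. For every prime $p$, every $n$ and every $\eps$ there is a local randomized algorithm which, given query access to any $g:\F^n\to\F$, outputs a local algorithm $M$ such that the following holds with probability at least $4/5$. The algorithm $M$ computes from $g$ a polynomial $P\in\P_d(\F^n)$ with
$$\dist(P,g)\le\min_{P^*\in\P_d(\F^n)}\dist(P^*,g)+\eps.$$
\end{thm}

Nothing is assumed about $g$ or about the characteristic. For fixed $p$ we have $Q=\eps^{-2}\log^{O(1)}(1/\eps)$, whereas $\Omega(\eps^{-2})$ queries are necessary (Lemma~\ref{lem:lower}). If $p$ grows and $\eps=p^{-O(1)}$, which is the setting of Bhowmick and Lovett \cite{BL15}, then $Q$ and $T$ are polynomial in $p$. Interpolation gives the whole polynomial.

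\begin{cor}\label{cor:global}
For $n\ge2$, the coefficients of a polynomial $P$ as in Theorem~\ref{thm:main} can be found, with probability at least $3/4$, using $Qn^d\log n$ nonadaptive queries and time $Tn^{d+1}\log n$.
\end{cor}

For fixed $p$, Lemma~\ref{lem:lower} shows that this task needs $\Omega(n^d/\eps^2)$ queries. Our results have two limitations. We treat only prime fields, and the running time is quasipolynomial in $1/\eps$, with an exponent that grows quickly with $d$. Note that for $\eps<p^{-n}$ the task is to find an exactly closest codeword. A running time polynomial in $1/\eps$ would do this in time polynomial in the block length.

\subsection{List decoding Reed--Muller codes}

For $t=a(p-1)+b$ with $0\le b<p-1$, let $\delta(t)=p^{-a}(1-b/p)$. This is the minimum distance of the code of order $t$ when $n$ is large. Bhowmick and Lovett proved that a ball of radius $\delta(e)-\eps$ contains at most $p^{cn^{d-e}}$ codewords of order $d$, first for fixed $p$ \cite{BL14} and then for $p>d$ with $c=c(d,s)$ \cite{BL15}. Their proofs use polynomial regularization, so $c$ grows extremely fast. We give a local list decoder at every radius, and it shows that $c$ is polynomial in $s$.

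Say that $P\in\P_d(\F^n)$ has \emph{strength} at most $k$ if it is a constant plus a sum of $k$ products $A_iB_i$, where $\deg A_i\le \ell_i$ and $\deg B_i\le d-\ell_i$ for some $1\le\ell_i\le d-1$.

\begin{thm}\label{thm:list}
There is a randomized algorithm that makes no queries and outputs a list of at most $T$ local algorithms. For every $g:\F^n\to\F$ and $P\in\P_d(\F^n)$, each of the following holds with probability at least $9/10$.
\begin{enumerate}
\item If $\dist(P,g)\le\delta(d)-\eps$, then a member of the list computes $P$ from $g$.
\item If $\dist(P,g)\le1-1/p-\eps$, then a member of the list computes from $g$ some $P'\in\P_d(\F^n)$ such that $\dist(P',g)\le\dist(P,g)+\eps/2$ and $P-P'$ has strength at most $s^C$.
\end{enumerate}
Moreover, for $1\le e\le d$, a ball of radius $\delta(e)-\eps$ contains at most $T^{n^{d-e}}$ codewords.
\end{thm}

\subsection{Correlation with polynomial phases}

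Let $\chi(a)=\exp(2\pi ia/p)$. For $f:\F^n\to\mathbb C$ write $\textnormal{corr}(f,P)=|\E_x f(x)\chi(-P(x))|$.

\begin{cor}\label{cor:corr}
Theorem~\ref{thm:main} and Corollary~\ref{cor:global} hold for every $f:\F^n\to\mathbb C$ with $|f|\le1$ in place of $g$, with the guarantee $\textnormal{corr}(f,P)\ge\max_{P^*}\textnormal{corr}(f,P^*)-\eps$.

In particular, fix $p>d$ and suppose that $\|f\|_{U^{d+1}}\ge\theta$. Then a polynomial $P\in\P_d(\F^n)$ with $\textnormal{corr}(f,P)\ge1/K$ can be selected, and evaluated at any point, with $K$ queries and in time $nK$. Here $K=\exp(\log^{O_{p,d}(1)}(4/\theta))$.
\end{cor}

Thus a function that correlates with a polynomial phase also correlates with a phase of the same degree that is determined by boundedly many of its translates. This holds in every characteristic, which may be surprising. Jamneshan, Shalom and Tao \cite{JST} showed that the corresponding statement for \emph{nonclassical} polynomials is false, already in degree $5$ over $\F_2$.

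\subsection{Proof overview}

Suppose that $P(x)$ can be computed, for most $x$, from a few queries together with the values $h(x)=(h_1(x),\dots,h_r(x))$ of some auxiliary polynomials of degree at most $\ell$. For $\ell=d$ this is trivially true of the closest codeword, with $h=P$. For $\ell=0$ the auxiliary polynomials are constants, and we can try all of their values. So the problem is to lower $\ell$ by one.

Restrict to a coset $x+U$ of a random subspace of small dimension. On this coset, $h$ is determined by $h(x)$ and by its Taylor coefficients of positive order. These coefficients have degree less than $\ell$ as functions of $x$, so they may serve as new auxiliary polynomials. It remains to find $h(x)$. Each candidate $h(x)+c$ yields a function on the coset. We measure how well this function passes certain low degree tests, and how well it agrees with $g$. These statistics are nearly the same on most cosets. Hence they determine $h(x)$ modulo a subspace $W$ of shifts $c$ that no statistic detects.

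The main observation is that undetectable shifts are harmless. The functions obtained by shifting $h$ by $c\in W$ are close to a single polynomial $G(x,c)$, which has degree at most $d$ even when the coordinates of $c$ are given weight $\ell$. We may therefore substitute for $c$ a polynomial of degree $\ell$ that cancels the $W$-component of $h$. The result is a new codeword that no longer depends on the part of $h(x)$ that we failed to find. By averaging, it can be made almost as close to $g$ as the old one. The number of auxiliary polynomials grows only polynomially in each of the $d$ rounds.

\subsection{Related work}

The case $d=1$ goes back to Goldreich and Levin \cite{GL}. Local list decoders of higher degree were given by Sudan, Trevisan and Vadhan \cite{STV} over large fields, and by Gopalan, Klivans and Zuckerman \cite{GKZ} up to the minimum distance over $\F_2$.

Decoding beyond the list decoding radius was begun by Tulsiani and Wolf \cite{TW}, for $d=2$. For binary quadratics, Bri\"et and Castro-Silva \cite{BC} find a nearly closest codeword, and Arunachalam, Dutt, Grewal and Gupte \cite{ADGG} find a correlated codeword in time $\poly(n,1/\eps)$. An implicit quadratic algorithm, which gives oracle access to its answer, appears in \cite{QB}. For $d=3$, Kim, Li and Tidor \cite{KLT} turn agreement $1/p+\eps$ into agreement $1/p+\eps'$ with $\poly(n)$ queries, where $1/\eps'$ is exponential in a quasipolynomial function of $1/\eps$. Their method follows the proof of a quantitative inverse theorem, and they remark that higher degrees over $\F_2$ seem out of its reach. For general $d$, Bhattacharyya, Hatami and Tulsiani \cite{BHT} decode words that are themselves polynomials of bounded degree. Hatami and Lovett \cite{HL} estimate the distance to the code with a constant number of queries.

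Several of our ingredients have precedents. Recovering the value of a biased polynomial from its derivatives is due to Bogdanov and Viola \cite{BV}, and Kaufman, Lovett and Porat \cite{KLP} used it to count codewords. Taking the derivatives along a small subspace, so that few of them suffice, is from \cite[Section 3]{BL15}. Replacing auxiliary polynomials by constants appears in \cite{BL14}, which relies on regularity and on the degree preserving lemma of \cite{BFHHL}. Our Lemma~\ref{lem:shift} plays the role of that lemma and needs no regularity.

\subsection{Organization}

Section~\ref{sec:prelim} collects three simple tools. Section~\ref{sec:shift} shows that undetectable shifts preserve the degree. The decoder is built in Section~\ref{sec:decode}, and Section~\ref{sec:list} applies it to list decoding.

\section{Preliminaries}\label{sec:prelim}

Constants in $O(\cdot)$ depend only on $d$, and $\poly(t)$ means $t^{O(1)}$. Logarithms are to base $2$. We write $\P_t$ for $\P_t(\F^n)$, and set $\P_t=\{0\}$ for $t<0$. Monomials are reduced, so their exponents are less than $p$. Let $D_wf(x)=f(x+w)-f(x)$. We use the following standard facts.
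\begin{itemize}
\item A function $f:\F^n\to\F$ is in $\P_{t-1}$ if and only if $D_{w_1}\cdots D_{w_t}f=0$ for all $w_1,\dots,w_t$.
\item A nonzero member of $\P_t$ is nonzero on at least a $\delta(t)\ge2^{-t}$ fraction of the points. The bound $\delta(t)$ is attained when $n$ is large.
\item (Taylor) If $f\in\P_t$ and $A:\F^\kappa\to\F^n$ is linear, then $f(x+Ay)=\sum_{|\alpha|\le t}f_\alpha(x)y^\alpha$ with $f_\alpha\in\P_{t-|\alpha|}$. There are at most $(\kappa+1)^t$ terms.
\item (Newton) Let $b_1,\dots,b_k$ be a basis of a vector space over $\F$, and let $\phi$ be a function from this space to another such space. Then
$$\phi\Big(\sum_ic_ib_i\Big)=\sum_{\alpha\in\{0,\dots,p-1\}^k}\ \prod_i\binom{c_i}{\alpha_i}\cdot D_{b_1}^{\alpha_1}\cdots D_{b_k}^{\alpha_k}\phi(0),$$
where $\binom{c_i}{\alpha_i}$ is a polynomial of degree $\alpha_i$ in $c_i$.
\end{itemize}

\subsection{The cube test}

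For $w\in(\F^n)^t$ and $\omega\in\{0,1\}^t$ let $\omega\cdot w=\sum_i\omega_iw_i$. The \emph{vote} of $f$ at $x$ is
$$v_w(x)=-\sum_{\omega\ne0}(-1)^{|\omega|}f(x+\omega\cdot w).$$
It equals $f(x)$ exactly when $D_{w_1}\cdots D_{w_t}f(x)=0$. Taking $t=d+1$, a union bound shows that for $P\in\P_d$,
\begin{equation}\label{eq:vote}
\dist(f,P)\le2^{-d-4}\quad\Longrightarrow\quad\Pr_w[v_w(x)=P(x)]\ge7/8\ \text{ for every }x.
\end{equation}
The next lemma is well known (see \cite{AKKLR} for $p=2$). We include the proof to show that the constant does not depend on $p$.

\begin{lemma}[Cube test]\label{lem:cube}
Let $0\le t\le d+1$. If $\Pr_{x,w}[D_{w_1}\cdots D_{w_t}f(x)\ne0]\le\rho$, then $f$ is within distance $O(\rho)$ of a member of $\P_{t-1}$.
\end{lemma}

\begin{proof}
We may assume $t\ge1$ and $\rho<2^{-2t-2}$. Fix $x$ and choose $w,w'$ independently. For $\omega\ne0$ the pair $(x+\omega\cdot w,w')$ is uniform. So, with probability at least $1-2^t\rho$,
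$$v_w(x)=\sum_{\omega,\omega'\ne0}(-1)^{|\omega|+|\omega'|}f(x+\omega\cdot w+\omega'\cdot w').$$
The right side is symmetric in $w,w'$. Hence the most popular vote $\tilde f(x)$ is cast with probability at least $1-2^{t+1}\rho$, and $\dist(f,\tilde f)=O(\rho)$.

Now fix $x$ and $u\in(\F^n)^t$. Choose $w^0,\dots,w^t\in(\F^n)^t$ independently, and let $w^\omega=w^0+\sum_i\omega_iw^i$. Then
$$\sum_\omega(-1)^{|\omega|}v_{w^\omega}(x+\omega\cdot u)=-\sum_{\omega'\ne0}(-1)^{|\omega'|}\sum_\omega(-1)^{|\omega|}f\Big(x+\omega'\cdot w^0+\sum_i\omega_i(u_i+\omega'\cdot w^i)\Big).$$
Each inner sum on the right is over a uniformly random cube. With probability at least $1-2^{2t+1}\rho-2^t\rho>0$, all these sums vanish and all votes on the left agree with $\tilde f$. Thus $D_{u_1}\cdots D_{u_t}\tilde f(x)=0$.
\end{proof}

\subsection{Sampling inside a coset}

A \emph{sample} with parameters $(\kappa,m,m')$ consists of a linear map $A:\F^\kappa\to\F^n$, of $m$ tuples $(y_0,\dots,y_{d+1})\in(\F^\kappa)^{d+2}$, and of $m'$ points $y\in\F^\kappa$, all uniform and independent. The \emph{estimate at $x$} of a function $\psi:(\F^n)^{d+2}\to[0,1]$ is the average of $\psi(x+Ay_0,Ay_1,\dots,Ay_{d+1})$ over the $m$ tuples. The \emph{fine estimate at $x$} of a function $\psi:\F^n\to[0,1]$ is the average of $\psi(x+Ay)$ over the $m'$ points.

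\begin{lemma}[Sampling]\label{lem:sample}
Let $N\ge2$ and $0<\beta,\gamma,\gamma'\le1/2$. There are parameters
$$\kappa=O\Big(1+\log_p\frac N{\beta\gamma\gamma'}\Big),\quad m=O\Big(\gamma^{-2}\log\frac N\beta+\kappa^d\log p\Big),\quad m'=O\Big(\gamma'^{-2}\log\frac N\beta\Big)$$
such that for every $x$, and every $N$ functions of each of the two kinds, the following hold with probability at least $1-\beta$.
\begin{enumerate}
\item All estimates at $x$ are within $\gamma$ of the corresponding means $\E\psi$, and all fine estimates at $x$ are within $\gamma'$.
\item Every nonzero member of $\P_d(\F^\kappa)$ is nonzero on at least a $2^{-d-1}$ fraction of the $m$ points $y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_A$ be the average of $\psi(x+Ay_0,Ay_1,\dots,Ay_{d+1})$ over all tuples. The $2d+4$ vectors of two random tuples are linearly dependent with probability at most $p^{2d+4-\kappa}$. Otherwise their images under $A$ are uniform and independent. Hence $\E_A(\psi_A-\E\psi)^2\le p^{2d+4-\kappa}$. By the inequalities of Chebyshev and Hoeffding, the estimate errs by more than $\gamma$ with probability at most $4\gamma^{-2}p^{2d+4-\kappa}+2\exp(-\gamma^2m/2)$. Fine estimates are treated in the same way. Part 2 fails with probability at most $p^{(\kappa+1)^d}\exp(-2^{-2d-1}m)$, again by Hoeffding's inequality. A union bound completes the proof.
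\end{proof}

The \emph{fit} of $\phi:\F^\kappa\to\F$ is a member of $\P_d(\F^\kappa)$ that agrees with $\phi$ on the largest number of the points $y_0$.

\begin{claim}\label{claim:fit}
Let $P\in\P_d$ and $\dist(f,P)\le2^{-d-4}$. Suppose that the estimate at $x$ of the indicator of $f\ne P$ errs by at most $2^{-d-4}$, and that part 2 of Lemma~\ref{lem:sample} holds. Then the fit of $y\mapsto f(x+Ay)$ is $y\mapsto P(x+Ay)$.
\end{claim}

\begin{proof}
This polynomial errs on at most a $2^{-d-3}$ fraction of the points $y_0$. Any other polynomial errs on at least a $2^{-d-1}-2^{-d-3}$ fraction, which is larger.
\end{proof}

\subsection{Approximate periods}

Let $X$ be a vector space over $\F$ of dimension at most $r$. A vector $z\in X$ is a \emph{$\gamma$-period} of $\tau:X\to\mathbb R$ if $|\tau(c+z)-\tau(c)|\le\gamma$ for all $c\in X$.

\begin{lemma}[Few functions detect all non-periods]\label{lem:period}
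For every family $\mathcal T$ of functions $X\to\mathbb R$ and every $\gamma>0$, there are a subspace $V\subseteq X$ and a subfamily $\mathcal T_0$ of size at most $r$ such that:
\begin{enumerate}
\item every $z\in V$ is a $\gamma$-period of all members of $\mathcal T$;
\item every common $\gamma/(pr)$-period of the members of $\mathcal T_0$ lies in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\mathcal T_0$, let $V$ be the span of the common $\gamma/(pr)$-periods of its members. Then part 2 holds. Each $z\in V$ is a sum of at most $pr$ such periods, so it is a $\gamma$-period of all members of $\mathcal T_0$. Start with $\mathcal T_0=\emptyset$ and $V=X$. If part 1 fails for $z\in V$ and $\tau\in\mathcal T$, add $\tau$ to $\mathcal T_0$. The new subspace is contained in the old one and does not contain $z$. This can happen at most $r$ times.
\end{proof}

\section{Undetectable shifts preserve the degree}\label{sec:shift}

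From now on $\eta=\eta(d)>0$ is a small constant. It is chosen so that each quantity denoted by $O(\eta)$ below is at most $2^{-d-4}$.

Fix $1\le\ell\le d$ and a family of functions $f_c:\F^n\to\F$ indexed by $c\in\F^r$. We write $\Delta$ for differences in the index. That is, $\Delta_zf_c=f_{c+z}-f_c$, and $\Delta_{\mathbf z}=\Delta_{z_1}\cdots\Delta_{z_j}$ for $\mathbf z=(z_1,\dots,z_j)$.

\begin{define}[Tests]\label{def:test}
Let $0\le j\le\lfloor d/\ell\rfloor$, $\mathbf z\in(\F^r)^j$ and $S\in\P_{d-j\ell}$. The test $\tau_{\mathbf z,S}:\F^r\to[0,1]$ has order $t=\max(d-(j+1)\ell+1,0)$ and is given by
$$\tau_{\mathbf z,S}(c)=\Pr_{x,w_1,\dots,w_t}\big[D_{w_1}\cdots D_{w_t}(\Delta_{\mathbf z}f_c-S)(x)\ne0\big].$$
\end{define}

The order is chosen so that the Taylor coefficients of $S$ of order at least $t$ lie in $\P_{\ell-1}$. The \emph{weighted degree} of a polynomial $G(x,c)$ is its degree when the coordinates of $x$ have weight $1$ and those of $c$ have weight $\ell$. We write $G_c=G(\cdot,c)$.

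\begin{lemma}\label{lem:shift}
Let $P\in\P_d$ and $\dist(f_0,P)\le\eta$. Let $V\subseteq\F^r$ be a subspace all of whose elements are $\eta$-periods of all tests. Then there is a polynomial $G:\F^n\times V\to\F$ of weighted degree at most $d$ such that $G_0=P$ and $\dist(f_c,G_c)=O(\eta)$ for every $c\in V$.
\end{lemma}

\begin{proof}
Let $J=\lfloor d/\ell\rfloor+1$. We first show, by induction on $0\le j\le J$, that for every $\mathbf z\in V^j$ the function $\Delta_{\mathbf z}f_0$ is within $O(\eta)$ of a member of $\P_{d-j\ell}$. The case $j=0$ is the hypothesis. Let $j<J$, and let $\Delta_{\mathbf z}f_0$ be within $O(\eta)$ of $S\in\P_{d-j\ell}$. A union bound over the vertices of the cube gives $\tau_{\mathbf z,S}(0)=O(\eta)$. Every $z\in V$ is an $\eta$-period of this test, so $\tau_{\mathbf z,S}(z)=O(\eta)$ as well. By Lemma~\ref{lem:cube}, $\Delta_{\mathbf z}f_z-S$ is within $O(\eta)$ of some $S'\in\P_{d-(j+1)\ell}$. Hence so is $\Delta_{\mathbf z}f_z-\Delta_{\mathbf z}f_0=\Delta_z\Delta_{\mathbf z}f_0$. This completes the induction. It has at most $d+1$ steps, so the constants depend only on $d$.

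By the case $j=1$, each $f_c$ with $c\in V$ is within $O(\eta)$ of a polynomial $G_c\in\P_d$, and we take $G_0=P$. For $\mathbf z\in V^j$ with $j\le J$, the polynomial $\Delta_{\mathbf z}G_0\in\P_d$ is within $O(\eta)$ of $\Delta_{\mathbf z}f_0$, and hence of a member of $\P_{d-j\ell}$. Distinct members of $\P_d$ are at distance at least $2^{-d}$, so
$$\Delta_{\mathbf z}G_0\in\P_{d-j\ell}.$$
In particular $\Delta_{\mathbf z}G_0=0$ for all $\mathbf z\in V^J$. By the identity $\Delta_z\Delta_{z'}=\Delta_{z+z'}-\Delta_z-\Delta_{z'}$, the same is true for all $j>J$. Now apply Newton's formula to $c\mapsto G_c$ in a basis of $V$. The term indexed by $\alpha$ is a polynomial of degree $|\alpha|$ in $c$ times a member of $\P_{d-|\alpha|\ell}$. So $G(x,c)=G_c(x)$ has weighted degree at most $d$.
\end{proof}

\section{Local decoding at every radius}\label{sec:decode}

\subsection{Basic definitions}

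It is convenient to decode with respect to an arbitrary \emph{objective} $\Phi:\F^n\times\F\to[0,1]$. A query at $x$ returns $\Phi(x,\cdot)$, and arithmetic on these values has unit cost. Let
$$\val(P)=\E_x\,\Phi(x,P(x)).$$
A word $g$ corresponds to $\Phi(x,y)=1_{g(x)=y}$, for which $\val(P)=1-\dist(P,g)$.

\begin{define}[Rule]
A rule with $r$ arguments and offset set $\Lambda\subseteq\F^n$ is a deterministic procedure that computes a table $R(x,\cdot):\F^r\to\F$ from the answers to the queries at $\Lambda$ and at $x+\Lambda$. It makes no other use of $x$.
\end{define}

\begin{define}[Presentation]
A rule $R$ presents $P\in\P_d$ at level $\ell$ if there is $h=(h_1,\dots,h_r)\in(\P_\ell)^r$ such that $\Pr_x[R(x,h(x))\ne P(x)]\le\eta$.
\end{define}

The theorem follows from $d$ applications of the next lemma, which we prove in Section~\ref{sec:reduce}.

\begin{lemma}[Lowering the level]\label{lem:reduce}
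Let $1\le\ell\le d$ and $r\ge1$. There is a procedure that takes a rule $R$ with $r$ arguments and offset set $\Lambda$, a random sample $\sigma$, and an advice string of $\poly(r+s)$ field elements, and produces a rule $R'$ with $\poly(r+s)$ arguments. It has the following properties, where $B=p^2\,\poly((r+s)\log p)$.
\begin{enumerate}
\item The offset set $\Lambda'$ of $R'$ depends only on $\Lambda$ and $\sigma$, and $|\Lambda'|\le B(|\Lambda|+\eps^{-2})$. A table of $R'$ is computed from $B$ tables of $R$ in additional time $n\,p^{\poly(r+s)}$.
\item Suppose that $R$ presents $P$ at level $\ell$. Then there are a subspace $W\subseteq\F^r$, a polynomial $G:\F^n\times W\to\F$ of weighted degree at most $d$ with $G_0=P$, and a polynomial map $\lambda:\F^n\to W$ of degree at most $\ell$, such that the following hold for $P'(x)=G(x,\lambda(x))\in\P_d$.
\begin{enumerate}
\item The polynomial $P'$ and all $G_c$ with $c\in W$ have value at least $\val(P)-\eps/(2d)$.
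\item With probability at least $1-1/(10d)$ over $\sigma$, there is an advice string for which $R'$ presents $P'$ at level $\ell-1$.
\end{enumerate}
\end{enumerate}
\end{lemma}

Let $R_d(x,z)=z$ be the rule with one argument and no queries. It presents every $P\in\P_d$ at level $d$, with $h=P$. Apply Lemma~\ref{lem:reduce} for $\ell=d,\dots,1$ with independent samples. This gives rules $R_{d-1},\dots,R_0$, which depend on the advice and have $\poly(s)$ arguments each. Let $a$ consist of all the advice strings together with a value $z$ for the arguments of $R_0$, and define
$$f^a(x)=R_0(x,z).$$
There are $N_0=p^{\poly(s)}$ choices of $a$. All functions $f^a$ have the same offset set, of size $p^{2d}\eps^{-2}\poly(s\log p)$, and each is evaluated in time $n\,p^{\poly(s)}$. Since the members of $\P_0$ are constants, we obtain the following.

\begin{cor}\label{cor:chain}
Fix $\Phi$ and $P\in\P_d$. With probability at least $9/10$ over the samples, there are a string $a$ and polynomials $P=P^{(d)},P^{(d-1)},\dots,P^{(0)}$ such that $P^{(\ell-1)}$ arises from $P^{(\ell)}$ as in Lemma~\ref{lem:reduce}, and $R_\ell$ presents $P^{(\ell)}$ at level $\ell$. Moreover $\dist(f^a,P^{(0)})\le\eta$ and $\val(P^{(0)})\ge\val(P)-\eps/2$.
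\end{cor}

Let $M_a$ be the algorithm that outputs the vote of $f^a$ at $x$ for a random $w\in(\F^n)^{d+1}$. It is local. By \eqref{eq:vote}, it computes any polynomial in $\P_d$ that is within $2^{-d-4}$ of $f^a$.

\subsection{Proof of Theorem~\ref{thm:main}}

We prove the theorem for any objective, with the guarantee $\val(P)\ge\max\val-\eps$. Draw the samples that define the functions $f^a$. By Corollary~\ref{cor:chain} applied to a polynomial of maximum value, with probability at least $9/10$ some $f^{a^*}$ is within $\eta$ of a polynomial of value at least $\max\val-\eps/2$. It remains to find a string that is almost as good as $a^*$.

Let $\rho_a=\Pr[D_{w_1}\cdots D_{w_{d+1}}f^a(x)\ne0]$, so that $\rho_{a^*}\le2^{d+1}\eta$. Let $\mathcal A$ be the set of $a$ with $\rho_a\le(2^{d+1}+2)\eta$. By Lemma~\ref{lem:cube}, for $a\in\mathcal A$ the function $f^a$ is within $O(\eta)$ of a unique $P^a\in\P_d$. Draw a new sample as in Lemma~\ref{lem:sample}, with $N=2N_0$, $\beta=1/10$, $\gamma=\eta$ and $\gamma'=\eps/4$. With probability at least $9/10$, the conclusion of that lemma holds at the point $0$ for the estimates of all $\rho_a$, for the estimates of $\dist(f^a,P^a)$ with $a\in\mathcal A$, and for the fine estimates of $\val(P^a)$ with $a\in\mathcal A$.

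The algorithm keeps those $a$ whose estimate of $\rho_a$ is at most $(2^{d+1}+1)\eta$. These lie in $\mathcal A$ and include $a^*$. For each of them it computes the fit of $y\mapsto f^a(Ay)$, which by Claim~\ref{claim:fit} is $y\mapsto P^a(Ay)$. From the fit and $m'$ direct queries it obtains the fine estimate of $\val(P^a)$. It outputs $M_a$ for the string with the largest estimate. Then $\val(P^a)\ge\val(P^{a^*})-\eps/2\ge\max\val-\eps$, and $M_a$ computes $P^a$.

The functions $f^a$ are evaluated at $2^{d+1}m=\poly(s\log p)$ points, and all of them use the same queries. Also $m'=\eps^{-2}\poly(s\log p)$. So at most $Q$ queries are made, and their positions depend only on the samples. The running time is $n\,p^{\poly(s)}$. \qed

\subsection{Proof of Lemma~\ref{lem:reduce}}\label{sec:reduce}

Let $R$ present $P$ at level $\ell$ by means of $h$. We first define $W$, $G$ and $\lambda$. Then we describe $R'$, and check that it uses only the permitted information.

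\paragraph{The subspaces.}
Let $f_c(x)=R(x,h(x)+c)$ for $c\in\F^r$, so that $\dist(f_0,P)\le\eta$. Apply Lemma~\ref{lem:period}, with $\gamma=\eta$, to the family of all tests of Definition~\ref{def:test}. We obtain a subspace $V$ and tests $\tau_i=\tau_{\mathbf z_i,S_i}$ of orders $t_i$, for $1\le i\le k\le r$. Lemma~\ref{lem:shift} gives a polynomial $G$ on $\F^n\times V$ with $G_0=P$ and $\dist(f_c,G_c)\le2^{-d-4}$ for all $c\in V$.

Define $\nu:V\to[0,1]$ by $\nu(c)=\val(G_c)$. Apply Lemma~\ref{lem:period} to the single function $\nu$, with $\gamma=\eps/(2d)$. We obtain a subspace $W\subseteq V$ that contains every $\eps/(2dpr)$-period of $\nu$, and on which $\nu\ge\val(P)-\eps/(2d)$.

Fix a linear projection $\pi$ of $\F^r$ onto $W$. For $c_0\in W$ let
$$\lambda(x)=c_0-\pi h(x),\qquad P'(x)=G(x,\lambda(x)).$$
The map $\lambda$ has degree at most $\ell$, so $P'\in\P_d$. If $c_0$ is uniform in $W$, then so is $\lambda(x)$ for every $x$. Hence the expectation of $\val(P')$ is the average of $\nu$ over $W$. Fix $c_0$ for which $\val(P')$ is at least this average. This proves 2(a). None of these choices depends on $\sigma$.

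\paragraph{The sample.}
Let $\sigma$ be a sample as in Lemma~\ref{lem:sample}, with
$$N=(r+1)p^r,\qquad\beta=\frac\eta{20d},\qquad\gamma=\frac\eta{4pr},\qquad\gamma'=\frac\eps{8dpr}.$$
Then $\kappa=O(r+s)$, while $m$ and $\eps^2m'$ are at most $p^2\poly((r+s)\log p)$. Call $x$ \emph{typical} if the conclusion of that lemma holds at $x$ for the estimates of $\tau_i(c)$, where $i\le k$ and $c\in\F^r$, for the estimates of $\dist(f_c,G_c)$, where $c\in V$, and for the fine estimates of $\nu(c)$, where $c\in V$. For each $x$, the probability that $x$ or $0$ is not typical is at most $\eta/(10d)$. By Markov's inequality, with probability at least $1-1/(10d)$ the point $0$ is typical and so are all but an $\eta$ fraction of the points $x$. Assume from now on that this is the case.

\paragraph{The new auxiliary polynomials.}
Let $H_x(y)=h(x+Ay)-h(x)$. Let $S_{i,x}(y)$ be the part of $S_i(x+Ay)$ that consists of the monomials in $y$ of degree at least $t_i$. Let $h'(x)$ be the list of all coefficients of $H_x$ and of $S_{1,x},\dots,S_{k,x}$, padded with zeros to length $2r(\kappa+1)^d$. By Taylor expansion and the choice of $t_i$, every entry of $h'$ lies in $\P_{\ell-1}$. Moreover, $S_{i,x}(y)$ and $S_i(x+Ay)$ have the same derivatives of order $t_i$ in $y$.

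The advice consists of the tuples $\mathbf z_i$, a basis of $V$, the matrix $\pi$, and the vectors $c_0$, $h(0)$ and $h'(0)$. These are $\poly(r+s)$ field elements.

\paragraph{The new rule.}
We describe the computation of $R'(x,h'(x))$. Any other argument is read as a list of coefficients and is processed in the same way. The output is $0$ if the advice is malformed or if a search below fails. For $b\in\F^r$ define
$$\phi_{x,b}(y)=R\big(x+Ay,\ b+H_x(y)\big),\qquad y\in\F^\kappa.$$
The rule can evaluate this function, and
\begin{equation}\label{eq:phi}
\phi_{x,b}(y)=f_{b-h(x)}(x+Ay).
\end{equation}
Using the advice $h'(0)$, it can also evaluate $\phi_{0,b}$. The rule proceeds in four steps, and we analyze each step for a typical $x$.

\emph{Step 1: find $h(x)$ modulo $V$.} Let $\hat\tau_{i,x}(b)$ be the fraction of the $m$ tuples for which
$$D_{y_1}\cdots D_{y_{t_i}}\big(\Delta_{\mathbf z_i}\phi_{x,b}-S_{i,x}\big)(y_0)\ne0,$$
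where $\Delta$ acts on the index $b$. By \eqref{eq:phi}, this is the estimate at $x$ of $\tau_i(b-h(x))$. Compute $\hat\tau_{i,0}$ in the same way. Search for $b\in\F^r$ such that
$$|\hat\tau_{i,x}(b+c)-\hat\tau_{i,0}(h(0)+c)|\le2\gamma\qquad\text{for all }i\le k,\ c\in\F^r.$$
The vector $b=h(x)$ qualifies. For any $b$ that qualifies, $u=b-h(x)$ is a $4\gamma$-period of every $\tau_i$. As $4\gamma=\eta/(pr)$, we have $u\in V$.

\emph{Step 2: recover the shifted polynomials on the coset.} For $c\in V$, let $\hat G_{x,c}$ be the fit of $\phi_{x,b+c}$, and let $\hat G_{0,c}$ be the fit of $\phi_{0,h(0)+c}$. By \eqref{eq:phi} and Claim~\ref{claim:fit},
$$\hat G_{x,c}(y)=G_{u+c}(x+Ay),\qquad\hat G_{0,c}(y)=G_c(Ay)\qquad\text{for all }y\in\F^\kappa.$$

\emph{Step 3: find $h(x)$ modulo $W$.} Let $\hat\nu_x(c)$ be the average of $\Phi(x+Ay,\hat G_{x,c}(y))$ over the $m'$ points, and define $\hat\nu_0(c)$ in the same way. These are fine estimates of $\nu(u+c)$ and $\nu(c)$, respectively. Search for $c^*\in V$ such that
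$$|\hat\nu_x(c^*+c)-\hat\nu_0(c)|\le2\gamma'\qquad\text{for all }c\in V.$$
The vector $c^*=-u$ qualifies. For any $c^*$ that qualifies, $u+c^*$ is a $4\gamma'$-period of $\nu$. As $4\gamma'=\eps/(2dpr)$, we have $u+c^*\in W$.

\emph{Step 4: output.} Let $c=c^*+c_0-\pi(b+c^*)$, which lies in $V$, and output $\hat G_{x,c}(0)$. Since $u+c^*=b+c^*-h(x)$ is fixed by $\pi$,
$$u+c=\pi(b+c^*-h(x))+c_0-\pi(b+c^*)=\lambda(x).$$
So the output is $G_{\lambda(x)}(x)=P'(x)$.

Thus $R'(x,h'(x))=P'(x)$ for every typical $x$, which proves 2(b).

\paragraph{Efficiency.}
Let $Y$ be the set of vertices $y_0+\omega\cdot(y_1,\dots,y_{d+1})$ of the $m$ sampled cubes, and let $Y'$ be the set of the $m'$ sampled points. For every argument and every advice string, the rule uses only the tables of $R$ at $x+AY$ and at $AY$, and direct queries at $x+AY'$ and at $AY'$. So we may take
$$\Lambda'=\Lambda\cup(AY+\Lambda)\cup AY',$$
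which has size at most $(2^{d+1}m+1)|\Lambda|+m'$. Note that the $m'$ points, whose number depends on $1/\eps$ quadratically, require no calls to $R$. All searches and fits are exhaustive and take time $p^{\poly(r+s)}$. Computing a query position takes a further factor $n$. This proves part 1. \qed

\subsection{Some more consequences}

\paragraph{Finding the whole polynomial.}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Run $M$ for $O(\log n)$ times at each of the at most $(n+1)^d$ points of $\{0,\dots,p-1\}^n$ whose coordinates sum to at most $d$, and take majorities. If $M$ computes $P$, then all these values are correct with probability at least $99/100$. Newton's formula recovers the coefficients of $P$ from them in time $O(n^d)\,\poly(\log p+\log n)$. The positions queried by $M_a$ do not depend on $a$, so all queries are nonadaptive.
\end{proof}

\paragraph{Polynomial phases.}

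\begin{proof}[Proof of Corollary~\ref{cor:corr}]
Let $\zeta$ range over the roots of unity of order $\lceil2\pi/\eps\rceil$, and let
$$\Phi_\zeta(x,y)=\tfrac12\big(1+\textnormal{Re}\,\zeta f(x)\chi(-y)\big).$$
For every $P$ we have $\textnormal{corr}(f,P)-\eps/2\le\max_\zeta\,(2\val_\zeta(P)-1)\le\textnormal{corr}(f,P)$. Run the algorithm with accuracy $\eps/4$, and regard $\zeta$ as part of the string $a$. The queries do not depend on $\zeta$, and $N_0$ grows by a factor $O(1/\eps)$. Corollary~\ref{cor:chain} is needed only for the best pair $(\zeta,P)$. This proves the first statement.

For the second, Mili\'cevi\'c \cite[Theorem 1]{Mil26} proved that if $p>d$, $|f|\le1$ and $\|f\|_{U^{d+1}}\ge\theta$, then some $P^*\in\P_d$ has $\textnormal{corr}(f,P^*)\ge\exp(-\log^{O_{p,d}(1)}(4/\theta))$. Take $\eps$ to be half of this bound.
\end{proof}

\paragraph{Lower bounds.}

\begin{lemma}\label{lem:lower}
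Fix $p$ and $d$. Let $\eps\le2^{-d-3}$, and let $n$ be large in terms of $\eps$. In any algorithm with the guarantee of Theorem~\ref{thm:main}, the selection and one evaluation together make $\Omega(\eps^{-2})$ queries. Any algorithm with the guarantee of Corollary~\ref{cor:global} makes $\Omega(n^d/\eps^2)$ queries. Both bounds hold even for adaptive queries.
\end{lemma}

\begin{proof}
Let $\theta=2^{d+2}\eps$ and choose $P\in\P_d$ uniformly. Independently for each $x$, let $g(x)=P(x)$ with probability $\theta$, and let $g(x)$ be uniform otherwise. The expected distance from $g$ of any other codeword exceeds that of $P$ by at least $\theta2^{-d}=4\eps$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ all distances are within $\eps$ of their expectations. In that case $P$ is the only valid answer.

Given $P$, the answer to a new query has Kullback--Leibler divergence $O(p\theta^2)$ from the uniform distribution. So $q$ queries reveal $O(qp\theta^2)$ bits of information about $P$. By Fano's inequality, guessing $P(0)$ with probability $\frac45\cdot\frac78-o(1)$ requires $\Omega(1)$ bits, and guessing $P$ with probability $\frac34-o(1)$ requires $\Omega(n^d)$ bits.
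\end{proof}

\section{Application: List decoding Reed--Muller codes}\label{sec:list}

Theorem~\ref{thm:list} follows from two lemmas that describe how the polynomial can change in Lemma~\ref{lem:reduce}. The first is a weighted form of a Schwartz--Zippel argument from \cite{BL14}.

\begin{lemma}\label{lem:rigid}
Let $\Phi(x,y)=1_{g(x)=y}$ and $1\le e\le d$. If $\dist(P,g)\le\delta(e)-\eps$ and $\ell>d-e$, then $P'=P$ in Lemma~\ref{lem:reduce}.
\end{lemma}

\begin{lemma}\label{lem:strength}
Let $\Phi$ be any objective. If $\val(P)>\E_{x,y}\Phi(x,y)+\eps/2$, then $P-P^{(0)}$ has strength $\poly(s)$ in Corollary~\ref{cor:chain}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Draw the samples and output all the algorithms $M_a$. With probability at least $9/10$, one of them computes the polynomial $P^{(0)}$ of Corollary~\ref{cor:chain}. In part 1 we have $P^{(0)}=P$, by Lemma~\ref{lem:rigid} with $e=d$. Part 2 follows from Lemma~\ref{lem:strength}, since $\E_{x,y}\Phi(x,y)=1/p$.

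For the last statement, let $\mathcal L$ be the set of codewords within $\delta(e)-\eps$ of $g$. By Lemma~\ref{lem:rigid}, each $P\in\mathcal L$ has $P^{(d-e)}=P$. So with probability at least $9/10$, it is presented by $R_{d-e}$ at level $d-e$ for some advice. Fix samples for which this holds for at least $9/10$ of $\mathcal L$. Since $\eta<2^{-d-1}$, the advice and the $\poly(s)$ auxiliary polynomials determine $P$. Each auxiliary polynomial has at most $(n+1)^{d-e}$ coefficients. Therefore
$$|\mathcal L|\le\tfrac{10}9\,N_0\,p^{\poly(s)(n+1)^{d-e}}\le T^{n^{d-e}}.\qedhere$$
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rigid}}

It suffices to show that $G(x,c)$ does not depend on $c\in W$. Suppose that it has degree $k$ in some coordinate $c_1$, where $1\le k\le p-1$. The coefficient of $c_1^k$ is a nonzero polynomial of degree at most $d-k\ell$ in the remaining variables. Whenever it does not vanish, at most $k$ values of $c_1$ give $G(x,c)=g(x)$. Hence
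$$\Pr_{x,c}[G(x,c)\ne g(x)]\ge\delta(d-k\ell)\Big(1-\frac kp\Big)\ge\delta(d-k\ell+k)\ge\delta(e).$$
For the second inequality, multiply a codeword of order $d-k\ell$ and minimum weight by $\prod_{i<k}(y-i)$, where $y$ is a new variable. The third holds because $d-k\ell+k\le d-\ell+1\le e$. On the other hand, part 2(a) of Lemma~\ref{lem:reduce} gives $\dist(G_c,g)<\delta(e)$ for every $c\in W$. This is a contradiction. \qed

\subsection{Proof of Lemma~\ref{lem:strength}}

At level $\ell=d$, the bound on the weighted degree forces $G(x,c)=P(x)+L(c)$ with $L$ linear. If $L\ne0$, then the average of $\val(G_c)$ over $W$ is $\E_{x,y}\Phi(x,y)$, contrary to part 2(a) of Lemma~\ref{lem:reduce}. So $P^{(d-1)}=P$.

At a level $1\le\ell\le d-1$, write $G(x,c)-G(x,0)=\sum_ic_iG_i(x,c)$ in coordinates on $W$, where each $G_i$ has weighted degree at most $d-\ell$. Then
$$P^{(\ell-1)}(x)-P^{(\ell)}(x)=\sum_i\lambda_i(x)\,G_i(x,\lambda(x)).$$
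This is a sum of $\poly(s)$ products, whose factors have degrees at most $\ell$ and $d-\ell$. Summing over $\ell$ proves the lemma. \qed

\subsection{Bias implies low rank}

The structure theorem of Green and Tao \cite{GT}, Kaufman and Lovett \cite{KL}, and Bhowmick and Lovett \cite{BL15} is the case of an objective that does not depend on $x$. Suppose that $P\in\P_d$ and $|\E_x\chi(P(x))|\ge2\eps$. Take $\Phi(x,y)=\frac12(1+\textnormal{Re}\,\zeta\chi(y))$, with $|\zeta|=1$ chosen so that $\val(P)\ge\frac12+\eps$. Every query has the same answer, so every $f^a$ is constant. Then $P^{(0)}$ is constant too, being within $\eta$ of a constant. By Lemma~\ref{lem:strength}, $P$ has strength $\poly(s)$, for every prime $p$. For $p>d$, polynomial bounds are due to Janzer \cite{Jan} and Mili\'cevi\'c \cite{Mil19}, and linear bounds follow from the work of Chen and Ye \cite{CY}. We record this deduction to show that the structure theorem and the list size bounds of \cite{BL15} over prime fields both come from the same decoder.

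\end{document}
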